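\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Extremal curves for the circulation inequality]{Existence of extremal curves for the Bourgain-Brezis-Mironescu circulation inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the best constant in the circulation inequality of Bourgain, Brezis and Mironescu is attained by a closed curve in every dimension $n\geq3$. This settles the existence part of the problem of optimal constants posed by Brezis and Van Schaftingen. More precisely, we show that every extremal divergence-free measure is carried by a single simple closed curve of class $C^{1,\alpha}$, and that maximizing sequences are compact up to translations and dilations (Theorem \ref{thm1}). The same holds for the Bourgain-Brezis div-curl inequality in $\R^3$ (Theorem \ref{thm2}). Rearrangement is not available for these problems, and we obtain extremal measures by combining concentration compactness with dilation invariance. A quantitative closing argument then shows that they are curves. The first step also gives extremals for the limiting Sobolev inequality of every elliptic canceling operator (Theorems \ref{thm3} and \ref{thm4}).
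\end{abstract}

\maketitle

{\small {\bf Keywords:} Concentration compactness principle; Extremal curves; Bourgain-Brezis inequalities; Divergence-free measures; Canceling operators.}

\section{Introduction}

Our starting point is the circulation inequality of Bourgain, Brezis and Mironescu \cite{BBM}:
\begin{equation}\label{circ}
\Big|\int_\Gamma\varphi\cdot t\Big|\leq A_n\,|\Gamma|\,\|\nabla\varphi\|_{L^n(\R^n)}.
\end{equation}
Here $n\geq2$, $\Gamma\subset\R^n$ is a closed rectifiable curve with length $|\Gamma|$ and unit tangent $t$, and $\varphi\in C_c^\infty(\R^n;\R^n)$. Matrices carry the Hilbert-Schmidt norm, and $A_n$ denotes the best constant. The inequality holds although $W^{1,n}$ does not embed in $L^\infty$. An elementary proof was given by Van Schaftingen \cite{VS1}.

Let $\mathcal M_0$ be the space of finite $\R^n$-valued measures $\mu$ on $\R^n$ with $\dive\mu=0$, and write $\|\mu\|$ for the total variation. A closed curve defines an element $[\Gamma]\in\mathcal M_0$ by $\int\varphi\cdot d[\Gamma]=\int_\Gamma\varphi\cdot t$, and $\|[\Gamma]\|\leq|\Gamma|$. Bourgain and Brezis \cite{BB1,BB2} extended \eqref{circ} to all of $\mathcal M_0$.

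\medskip
\noindent\textbf{Theorem A.} There is a smallest finite constant $A_n^*$ such that, for all $\mu\in\mathcal M_0$,
\begin{equation}\label{meas}
N(\mu):=\sup\Big\{\int\varphi\cdot d\mu:\ \varphi\in C_c^\infty,\ \|\nabla\varphi\|_{L^n}\leq1\Big\}\leq A_n^*\|\mu\|.
\end{equation}
Moreover, there is a smallest finite constant $S$ such that
\begin{equation}\label{divcurl}
\|B\|_{L^{3/2}(\R^3)}\leq S\,\|\curl B\|
\end{equation}
whenever $B\in L^{3/2}(\R^3;\R^3)$, $\dive B=0$ and $\curl B$ is a finite measure.
\medskip

Van Schaftingen \cite{VS2} identified the algebraic condition behind these estimates. A homogeneous differential operator $L(D)$ with constant coefficients is \emph{cocanceling} if $\bigcap_{\xi\neq0}\ker L(\xi)=\{0\}$. The divergence is an example. Let $I_s=(-\Delta)^{-s/2}$ be the Riesz potential. The following Hardy-Littlewood-Sobolev inequality with $p=1$ goes back to \cite{VS2}. In this form it is contained in the theorem of Stolyarov \cite{St}, and it passes from $L^1$ functions to measures by mollification.

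\medskip
\noindent\textbf{Theorem B.} Let $n\geq2$, $0<s<n$, and let $L(D)$ be cocanceling. Then
\begin{equation}\label{hls}
\|I_s\mu\|_{L^{n/(n-s)}(\R^n)}\leq C\|\mu\|
\end{equation}
for every finite vector measure $\mu$ with $L(D)\mu=0$.
\medskip

Brezis and Van Schaftingen \cite{BVS} posed the problem of the optimal constants in \eqref{circ} and \eqref{meas} and of the curves which realize them. In the plane the problem reduces to the isoperimetric inequality, and circles are optimal. For $n\geq3$ it has, to our knowledge, remained open whether an optimal closed curve exists at all.

There are two obstacles. First, no symmetrization is known which respects the constraint $\dive\mu=0$, so Lieb's method \cite{Lieb} does not apply. Chen, Lu and Tao \cite{CLT} faced a similar lack of rearrangement for the Stein-Weiss inequalities on the Heisenberg group. They fixed the scale of a maximizing sequence by a dilation and applied the concentration compactness principle of Lions \cite{Lions}, in which the strict inequality between the two Lebesgue exponents forbids splitting. We carry this idea over to the endpoint $p=1$, and it produces an extremal \emph{measure}.

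Second, that measure need not look like a curve. Traversing a curve many times does not change the quotient in \eqref{circ}, so maximizing curves may have unbounded length at a fixed scale. Their limit could be a solenoid in the sense of Smirnov \cite{Sm}, such as an irrational winding spread over a torus. A solenoid can be an extreme point of the unit ball of $\mathcal M_0$, so strict convexity does not rule it out. Our main result does.

Let $\mathcal G$ be the group of maps $g(x)=a+\lambda x$ with $a\in\R^n$ and $\lambda>0$. It acts on vector measures by $\int\psi\cdot d(g\mu)=\int(\psi\circ g)\cdot d\mu$, preserving $\|\mu\|$ and $N(\mu)$.

\begin{theorem}\label{thm1}
Let $n\geq3$. There are a simple closed curve $\Gamma$ of class $C^{1,\alpha}$, for some $\alpha>0$, and a H\"older continuous field $\varphi$ such that
$$\|\nabla\varphi\|_{L^n}=1,\qquad\int_\Gamma\varphi\cdot t=A_n|\Gamma|.$$
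Furthermore, $A_n=A_n^*$ and the following hold.

(i) Every nonzero $\mu\in\mathcal M_0$ with $N(\mu)=A_n\|\mu\|$ is a positive multiple of $[\Gamma]$ for some such curve $\Gamma$.

(ii) If $\mu_j\in\mathcal M_0$, $\|\mu_j\|\leq1$ and $N(\mu_j)\to A_n$, then there are $g_j\in\mathcal G$ and such a curve $\Gamma$ with $N(g_j\mu_j-[\Gamma]/|\Gamma|)\to0$ along a subsequence.
\end{theorem}

\begin{remark}
The equality $A_n=A_n^*$ is known from Smirnov's decomposition, and attainment in the class of measures is the soft part of the theorem. The main point is that all extremals are embedded closed curves. We do not compute $A_n$, and we do not decide whether these curves are circles. For related curl inequalities with $p>1$, optimizers exist \cite{FL}, but the conjectured symmetric ones turned out not to be optimal \cite{BM}.
\end{remark}

The same method applies to \eqref{divcurl}. It shows that among steady currents of given total mass, the largest magnetic field in $L^{3/2}$ is produced by a single wire.

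\begin{theorem}\label{thm2}
The constant $S$ in \eqref{divcurl} is attained. If $B\neq0$ is any extremal, then $\curl B=c[\Gamma]$ with $c>0$ and a simple closed curve $\Gamma$ of class $C^{1,\alpha}$, for some $\alpha>0$.
\end{theorem}

The compactness behind these two theorems holds for every cocanceling constraint. Let $X$ be the space of finite $\R^\ell$-valued measures with $L(D)\mu=0$. Fix $0<s<n$ and put $q=n/(n-s)$. Let $R:L^q(\R^n;\R^\ell)\to L^q(\R^n;\R^{\ell'})$ be a bounded linear operator commuting with translations and dilations. Let $Y\subset L^q(\R^n;\R^{\ell'})$ be a closed subspace invariant under both. Consider the maximizing problem
\begin{equation}\label{max}
C_*=\sup\{\mathcal N(\mu):\mu\in X,\ \|\mu\|\leq1\},\qquad\mathcal N(\mu)=\inf_{F\in RI_s\mu+Y}\|F\|_{L^q}.
\end{equation}

\begin{theorem}\label{thm3}
Let $n\geq2$, let $L(D)$ be cocanceling, and assume $C_*>0$. If $\{\mu_j\}$ is a maximizing sequence for \eqref{max}, then there are $g_j\in\mathcal G$ and $\mu\in X$ with $\|\mu\|=1$ such that $\|I_s(g_j\mu_j-\mu)\|_{L^q}\to0$ along a subsequence. In particular, $C_*$ is attained.
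\end{theorem}

Finally, let $P(D)$ be a homogeneous operator of order $k\geq1$ with constant coefficients, acting on functions with values in a Euclidean space $V$. Suppose that it is \emph{elliptic}, that is, $P(\xi)$ is injective for $\xi\neq0$. Suppose also that it is \emph{canceling}, that is, $\bigcap_{\xi\neq0}P(\xi)V=\{0\}$. By \cite{VS2},
\begin{equation}\label{canc}
\|D^{k-1}u\|_{L^{n/(n-1)}}\leq C_P\|P(D)u\|_{L^1},\qquad u\in C_c^\infty(\R^n;V),
\end{equation}
where $C_P$ denotes the best constant. This family contains the Korn-Sobolev inequality of Strauss \cite{Str} and the Hodge-Sobolev inequalities of \cite{BB2,LS}.

\begin{theorem}\label{thm4}
Let $n\geq2$ and let $P(D)$ be elliptic and canceling. There is $u\in W^{k-1,1}_{loc}(\R^n;V)$ such that $P(D)u$ is a measure of total variation one and $\|D^{k-1}u\|_{L^{n/(n-1)}}=C_P$.
\end{theorem}

Throughout, $n'=n/(n-1)$, $\|\cdot\|_p$ is the norm of $L^p(\R^n)$, and $B(x,r)$ is an open ball.

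\section{The Proof of Theorem \ref{thm1}}

In this section we show that extremal measures are curves. Their existence comes from Theorem \ref{thm3}, whose proof in Section 4 is independent of what follows. The plan is to take the shortest closed curve which is extremal up to an error $\delta$. Its strands stay a distance comparable to $\delta$ apart, and this will force its length to remain bounded as $\delta\to0$.

Let $\mathcal D$ be the space of $\varphi\in W^{1,n}_{loc}(\R^n;\R^n)$ with $\nabla\varphi\in L^n$, modulo constants. Test fields are dense in $\mathcal D$: mollify, subtract the mean over a large annulus, and cut off in that annulus. By Theorem A, each $\sigma\in\mathcal M_0$ defines a bounded functional $\langle\sigma,\cdot\rangle$ on $\mathcal D$.

If $\sigma$ has compact support, then $\sigma(\R^n)=0$. The same approximation then gives $\langle\sigma,\varphi\rangle=\lim_{\varepsilon\to0}\int\varphi_\varepsilon\cdot d\sigma$, where $\varphi_\varepsilon$ is the mollification of $\varphi$. Thus the pairing depends only on $\varphi$ near the support of $\sigma$, and it is the usual integral when $\varphi$ is continuous. A cutoff and Poincar\'e's inequality give
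\begin{equation}\label{local}
|\langle\sigma,\varphi\rangle|\leq C_0\|\sigma\|\,\|\nabla\varphi\|_{L^n(B(x,2r))}\quad\text{if }\operatorname{supp}\sigma\subset\overline{B(x,r)}.
\end{equation}

A \emph{loop} $\Gamma$ is a closed Lipschitz curve, not necessarily simple. We parametrize it by arc length, $\gamma:\R/|\Gamma|\mathbb Z\to\R^n$, and write $|s-s'|$ for the distance in this circle.

Fix $A>0$, $\varphi\in\mathcal D$ and $\mu\in\mathcal M_0$ with $\|\mu\|=1$. Define the \emph{deficit} of a loop by
$$D(\Gamma)=A|\Gamma|-\langle[\Gamma],\varphi\rangle.$$
So that the argument can be used again in Section 3, we isolate three hypotheses.

\smallskip
(H1) $\langle\sigma,\varphi\rangle\leq A\|\sigma\|$ for all $\sigma\in\mathcal M_0$, and $\langle\mu,\varphi\rangle=A$. In particular $D\geq0$.

(H2) $|\varphi(x)-\varphi(y)|\leq AC_1|x-y|^\alpha$ for all $x,y$, with some $\alpha\in(0,1]$.

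(H3) For every loop $\Gamma$ and every $\psi\in\mathcal D$,
$$\Big|\Big\langle\frac{[\Gamma]}{|\Gamma|}-\mu,\psi\Big\rangle\Big|\leq C\Big(\frac{D(\Gamma)}{|\Gamma|}\Big)^{1/2}\|\nabla\psi\|_n.$$

The first two lemmas use only (H1). The first one is a gain of integrability.

\begin{lemma}\label{gain}
Under (H1), $I_1|\mu|\in L^{q}(\R^n)$ for some $q>n'$.
\end{lemma}

\begin{proof}
Choose $r_0>0$ such that $C_0\|\nabla\varphi\|_{L^n(B(x,2r_0))}\leq A/2$ for all $x$. Fix a center, which we take to be $0$, and let $r\leq r_0$. Put $m(r)=|\mu|(B(0,r))$ and $h=m(r)-m(r/2)$.

Let $\Phi(x)=\vartheta(|x|/r)x$, where $\vartheta$ is a fixed smooth function with $0\leq\vartheta\leq1$, $\vartheta=0$ on $[0,\frac12]$ and $\vartheta=1$ on $[1,\infty)$. The operator norm of $D\Phi$ is at most an absolute constant $K\geq1$. Define $\tilde\mu$ by
$$\int\psi\cdot d\tilde\mu=\int\psi(\Phi(x))\cdot D\Phi(x)\,d\mu(x).$$
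Testing with gradients shows that $\tilde\mu\in\mathcal M_0$. Since $D\Phi=0$ on $B(0,r/2)$,
$$\|\tilde\mu\|\leq1-m(r)+Kh,\qquad\|\mu-\tilde\mu\|\leq m(r)+Kh.$$
Also $\mu-\tilde\mu$ is supported in $\overline{B(0,r)}$. By (H1) and \eqref{local},
$$A=\langle\tilde\mu,\varphi\rangle+\langle\mu-\tilde\mu,\varphi\rangle\leq A\big(1-m(r)+Kh\big)+\frac A2\big(m(r)+Kh\big).$$
Hence $m(r)\leq3Kh$, that is, $m(r/2)\leq(1-\frac1{3K})m(r)$. Iterating, we find $\beta>0$ such that $|\mu|(B(x,r))\leq C\min\{1,r^\beta\}$ for all $x$ and $r$.

Now $I_1|\mu|\leq C\sum_{i\in\mathbb Z}f_i$ with $f_i(x)=2^{i(1-n)}|\mu|(B(x,2^i))$. Since $\int|\mu|(B(x,r))\,dx=Cr^n$, we have
$$\|f_i\|_q^q\leq C\,2^{i(n-(n-1)q)}\min\{1,2^{i\beta(q-1)}\}.$$
So $\sum_i\|f_i\|_q<\infty$ when $0<(n-1)q-n<\beta(q-1)$. This holds for $q$ slightly larger than $n'$.
\end{proof}

The next lemma also follows from Smirnov's theorem. We give a direct proof, using an action potential in the manner of Ma\~n\'e \cite{Ma}.

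\begin{lemma}\label{approx}
Under (H1), $\inf_\Gamma D(\Gamma)/|\Gamma|=0$.
\end{lemma}

\begin{proof}
Suppose that $D(\Gamma)\geq3\eta|\Gamma|$ for all loops, where $0<3\eta<A$. Take $\psi\in C_c^\infty$ with $A_n^*\|\nabla(\varphi-\psi)\|_n\leq\eta$, and put $a=A-2\eta$. Then $\int_\Gamma\psi\cdot t\leq a|\Gamma|$ for all loops, whereas $\langle\mu,\psi\rangle\geq A-\eta$.

Let $\pi(x)$ be the infimum of $a|\gamma|-\int_\gamma\psi\cdot t$ over Lipschitz paths $\gamma$ from $0$ to $x$. Closing a path by a segment shows that $\pi(x)$ is finite. Extending a path by a segment gives
$$\pi(y)-\pi(x)\leq a|y-x|-\int_{[x,y]}\psi\cdot t.$$
Thus $\pi$ is Lipschitz and $|\psi+\nabla\pi|\leq a$ almost everywhere.

The mollification $\mu_\varepsilon$ is smooth, integrable and divergence free, so $\int\nabla\pi\cdot\mu_\varepsilon=0$. Indeed, if $\pi$ is cut off at scale $r$, the error is at most $C\int_{|x|>r}|\mu_\varepsilon|$. It follows that $\int\psi\cdot\mu_\varepsilon\leq a$. Letting $\varepsilon\to0$ gives $\langle\mu,\psi\rangle\leq A-2\eta$, a contradiction.
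\end{proof}

In the next four lemmas we assume (H1)--(H3). Subtracting a constant from $\varphi$ and using (H2), we obtain
\begin{equation}\label{small}
D(\Gamma)\geq A\big(1-C_1(\diam\Gamma)^\alpha\big)|\Gamma|.
\end{equation}
Fix $\rho\in(0,\frac12]$ with $C_1(4\rho)^\alpha\leq\frac12$. For $0\leq\delta<\rho$ let
$$\mathcal A_\delta=\{\Gamma:\ \diam\Gamma\geq\rho,\ D(\Gamma)\leq A\delta\}.$$
If $\diam\Gamma\leq4\rho$, then \eqref{small} gives $D(\Gamma)\geq\frac A2|\Gamma|\geq A\diam\Gamma$. Therefore
\begin{equation}\label{gap}
\diam\Gamma>4\rho\quad\text{and}\quad|\Gamma|>8\rho\qquad\text{for all }\Gamma\in\mathcal A_\delta.
\end{equation}

\begin{lemma}\label{shortest}
The class $\mathcal A_\delta$ is nonempty for $0<\delta<\rho$. If $\Gamma_j\in\mathcal A_{\delta_j}$, $\delta_j\to\delta\in[0,\rho)$ and $\liminf|\Gamma_j|<\infty$, then there is $\Gamma\in\mathcal A_\delta$ with $|\Gamma|\leq\liminf|\Gamma_j|$. In particular, every nonempty $\mathcal A_\delta$ contains a shortest loop.
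\end{lemma}

\begin{proof}
By Lemma \ref{approx} there are loops $\Gamma_j$, of lengths $L_j$, with $D(\Gamma_j)/L_j\to0$. Traversing them several times, we may assume $L_j\to\infty$. Choose $x_0\in\operatorname{supp}\mu$, and put $U=B(x_0,\delta/4)$ and $\kappa=|\mu|(U)/2>0$. By (H3), $[\Gamma_j]/L_j\to\mu$ as distributions. Hence $\gamma_j^{-1}(U)$ has measure at least $\kappa L_j$ for large $j$.

Take a maximal $1$-separated subset of $\gamma_j^{-1}(U)$. It has $M\geq\kappa L_j/2$ points, which cut $\Gamma_j$ into $M$ arcs of length at least $1$. Close each arc by joining both of its ends to $x_0$ with segments. The integrals of $\varphi$ over these segments cancel in pairs. So the deficits of the $M$ new loops add up to at most $D(\Gamma_j)+AM\delta/2$. For large $j$, one of them has deficit at most
$$\frac{2D(\Gamma_j)}{\kappa L_j}+\frac{A\delta}2\leq A\delta.$$
Its diameter is at least $\rho$, since otherwise \eqref{small} would make its deficit at least $A/2$. Thus $\mathcal A_\delta\neq\emptyset$.

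For the second assertion, pass to a subsequence along which $|\Gamma_j|\leq T$ and the lengths converge to their lower limit. The loops stay in a bounded set. Indeed, if $\Gamma_j$ passed through a point $x$ with $|x|$ large, then \eqref{local} with $r=T$ would give $D(\Gamma_j)\geq\frac A2|\Gamma_j|\geq A\rho$. Parametrize the loops with constant speed on $\R/\mathbb Z$. A subsequence converges uniformly, and its derivatives converge weakly$^*$ in $L^\infty$. The diameters and the integrals of $\varphi$ converge, and length is lower semicontinuous. The limit is the required loop.
\end{proof}

Let $\Gamma_\delta$ be a shortest loop in $\mathcal A_\delta$, and let $L(\delta)$ be its length. We now cut $\Gamma_\delta$ where it comes close to itself. A similar surgery was used by Hernandez and Spector \cite{HS} for a different purpose.

\begin{lemma}\label{sep}
Let $\gamma$ parametrize $\Gamma_\delta$, where $0\leq\delta<\rho$ and $\mathcal A_\delta\neq\emptyset$. If $d=|\gamma(s)-\gamma(s')|\leq\delta/2$, then
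$$|s-s'|\leq(1+12C_1d^\alpha)\,d.$$
\end{lemma}

\begin{proof}
We may assume $s\neq s'$. These two times cut $\Gamma_\delta$ into arcs of lengths $\ell_1$ and $\ell_2$. Closing each arc by the chord gives loops $\Gamma^1,\Gamma^2$ with $|\Gamma^i|=\ell_i+d$ and $\diam\Gamma^i\leq\ell_i$. Moreover,
\begin{equation}\label{split}
D(\Gamma^1)+D(\Gamma^2)=D(\Gamma_\delta)+2Ad.
\end{equation}

Suppose that both diameters are at least $\rho$. Then $\ell_1,\ell_2>d$, so both loops are shorter than $\Gamma_\delta$. The right side of \eqref{split} is at most $2A\delta$, so one of them belongs to $\mathcal A_\delta$. This contradicts minimality.

We may therefore assume that $r:=\diam\Gamma^1<\rho$. Then $\diam\Gamma^2>\rho$ by \eqref{gap}. If $\ell_1=d$, there is nothing to prove. Otherwise $\Gamma^2$ is shorter than $\Gamma_\delta$, so $D(\Gamma^2)>A\delta\geq D(\Gamma_\delta)$. By \eqref{split}, $D(\Gamma^1)\leq2Ad$, and \eqref{small} yields
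\begin{equation}\label{chord}
\ell_1-d\leq C_1r^\alpha(\ell_1+d).
\end{equation}
Since $C_1r^\alpha\leq\frac12$, this first gives $r\leq\ell_1\leq3d$. Inserting these bounds in \eqref{chord} gives $\ell_1-d\leq12C_1d^{1+\alpha}$.
\end{proof}

The following lemma is the heart of the proof. It is the only place where we need $n\geq3$.

\begin{lemma}\label{bounded}
If $n\geq3$, then $L(\delta)$ remains bounded as $\delta\to0$.
\end{lemma}

\begin{proof}
Let $\delta>0$ be so small that $\tau:=12C_1\delta^\alpha\leq1$. Let $\gamma$ and $\tilde\gamma$ parametrize $\Gamma=\Gamma_\delta$ and $\tilde\Gamma=\Gamma_{\delta/2}$. Their lengths $L$ and $\tilde L$ satisfy $8\rho<L\leq\tilde L$. Put $h=\delta/8$ and $\eta(x)=(1-|x|/h)_+$, and consider the compactly supported Lipschitz field
$$\psi(x)=\frac1h\int_0^L\eta(x-\gamma(s))\,\dot\gamma(s)\,ds.$$

By Lemma \ref{sep}, the set of times at which either loop lies in a ball of radius $r\leq h$ has diameter at most $2r(1+\tau)$. This is less than a quarter of the length of the loop, so
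\begin{equation}\label{once}
|\gamma^{-1}(B(x,r))|,\ |\tilde\gamma^{-1}(B(x,r))|\leq2r(1+\tau)\qquad(x\in\R^n,\ r\leq h).
\end{equation}
Consequently $|\nabla\psi|\leq4/h$. The support of $\psi$ has volume at most $CLh^{n-1}$, and hence
\begin{equation}\label{e1}
\|\nabla\psi\|_n\leq C(L/\delta)^{1/n}.
\end{equation}
By \eqref{once} and the layer cake formula, $\int_0^{\tilde L}\eta(\tilde\gamma(u)-x)\,du\leq(1+\tau)h$ for every $x$. Fubini's theorem then gives
\begin{equation}\label{e2}
\int_{\tilde\Gamma}\psi\cdot t\leq(1+\tau)L.
\end{equation}

Next we bound the circulation along $\Gamma$ from below. We have
$$\int_\Gamma\psi\cdot t=\frac1h\iint\eta(\gamma(s')-\gamma(s))\Big(1-\frac12|\dot\gamma(s)-\dot\gamma(s')|^2\Big)ds\,ds'.$$
Since $\eta(\gamma(s')-\gamma(s))\geq(1-|s-s'|/h)_+$, the term $1$ contributes at least $L$. By Lemma \ref{sep}, the integrand vanishes unless $|s-s'|\leq2h$.

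Let $I$ be a time interval of length $\ell=4h=\delta/2$, and let $d$ be the length of the corresponding chord. Lemma \ref{sep} gives $d\geq(1-\tau)\ell$, so
$$\iint_{I\times I}|\dot\gamma(s)-\dot\gamma(s')|^2ds\,ds'=2(\ell^2-d^2)\leq64\tau h^2.$$
Integrate this over all positions of $I$. A pair with $|s-s'|\leq2h$ lies in $I\times I$ for a set of positions of measure at least $2h$. Therefore
$$\iint_{|s-s'|\leq2h}|\dot\gamma(s)-\dot\gamma(s')|^2ds\,ds'\leq32\tau hL,$$
and we conclude that
\begin{equation}\label{e3}
\int_\Gamma\psi\cdot t\geq(1-16\tau)L.
\end{equation}

Now apply (H3) to both loops. Together with \eqref{e1}, \eqref{e2} and \eqref{e3}, it gives
$$1-16\tau-(1+\tau)\frac L{\tilde L}\leq\Big\langle\frac{[\Gamma]}L-\frac{[\tilde\Gamma]}{\tilde L},\psi\Big\rangle\leq C\Big(\frac\delta L\Big)^{\frac12-\frac1n}.$$
Put $b=\min\{\alpha,\frac12-\frac1n\}$, which is positive because $n\geq3$. Since $L>8\rho$, we have shown that
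$$L(\delta)\geq(1-C\delta^b)\,L(\delta/2)$$
for all small $\delta$, with $C$ independent of $\delta$. For small $\delta_0$ the product $\prod_{i\geq0}(1-C(2^{-i}\delta_0)^b)$ is positive. Hence the sequence $L(2^{-i}\delta_0)$ is bounded. As $L$ is monotone, the lemma follows.
\end{proof}

\begin{lemma}\label{curve}
If $n\geq3$, then $\mu=[\Gamma]/|\Gamma|$ for a simple closed curve $\Gamma$ of class $C^{1,\alpha/2}$.
\end{lemma}

\begin{proof}
By Lemmas \ref{shortest} and \ref{bounded}, $\mathcal A_0$ is nonempty and contains a shortest loop $\Gamma$. Since $D(\Gamma)=0$, (H3) gives $\mu=[\Gamma]/|\Gamma|$. Lemma \ref{sep} with $\delta=0$ shows that $\Gamma$ is simple.

Let $I$ be a time interval of length $\ell\leq\rho$, with chord of length $d$. Let $\Gamma^1$ be the loop formed by $\gamma|_I$ and the chord. By \eqref{split} and $D\geq0$, we have $D(\Gamma^1)\leq2Ad$. As in \eqref{chord}, it follows that $\ell-d\leq2C_1\ell^{1+\alpha}$. If $(\dot\gamma)_I$ denotes the mean of $\dot\gamma$ over $I$, then
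$$\frac1\ell\int_I|\dot\gamma-(\dot\gamma)_I|^2=1-\frac{d^2}{\ell^2}\leq4C_1\ell^\alpha.$$
By Campanato's criterion, $\dot\gamma\in C^{0,\alpha/2}$.
\end{proof}

To verify (H3) we use the standard $2$-uniform smoothness of $L^n$. If $G,H\in L^n(\R^n;\R^d)$ and $\|G\|_n=1$, then
\begin{equation}\label{smooth}
\|G+H\|_n\leq1+\int|G|^{n-2}G\cdot H+\frac{n-1}2\|H\|_n^2.
\end{equation}
Indeed, H\"older's inequality shows that $u(z)=\|G+zH\|_n^2$ satisfies $u''\leq2(n-1)\|H\|_n^2$, and $\sqrt u\leq(1+u)/2$.

\medskip
\emph{The Proof of Theorem \ref{thm1}:} In Theorem \ref{thm3} take $L(D)=\dive$, $s=1$ and $RI_1\mu=\nabla(-\Delta)^{-1}\mu$. Let $Y$ be the space of matrix fields in $L^{n'}$ which annihilate the gradients of all test fields. By the Hahn-Banach theorem, $\mathcal N=N$. Hence $A:=A_n^*$ is attained, and maximizing sequences converge in the norm $N$ after passing to a subsequence and applying elements of $\mathcal G$.

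Let $\mu\in\mathcal M_0$ be any measure with $\|\mu\|=1$ and $N(\mu)=A$. Since $\mathcal D$ is reflexive, there is $\varphi\in\mathcal D$ with $\|\nabla\varphi\|_n=1$ and $\langle\mu,\varphi\rangle=A$. Then (H1) holds. The first variation in $\varphi$ gives
\begin{equation}\label{EL}
\langle\mu,\psi\rangle=A\int|\nabla\varphi|^{n-2}\nabla\varphi\cdot\nabla\psi,\qquad\psi\in\mathcal D.
\end{equation}

\emph{Step 1.} We prove (H2) by Widman's hole filling argument \cite{W}. Let $q>n'$ be given by Lemma \ref{gain}, and put $c=n/q'-1>0$. For $\psi\in C_c^\infty(B(x,2r))$ we have $|\psi|\leq CI_1|\nabla\psi|$, and so
$$|\langle\mu,\psi\rangle|\leq C\big\|I_1|\mu|\big\|_q\|\nabla\psi\|_{q'}\leq Cr^c\|\nabla\psi\|_n.$$
By density this extends to $W_0^{1,n}(B(x,2r))$.

Let $E(r)=\int_{B(x,r)}|\nabla\varphi|^n$. In \eqref{EL} take $\psi=\zeta(\varphi-\bar\varphi)$. Here $\zeta$ is a standard cutoff between $B(x,r)$ and $B(x,2r)$, and $\bar\varphi$ is the mean of $\varphi$ over the annulus between them. Poincar\'e's inequality on the annulus gives $\|\nabla\psi\|_n\leq C$ and
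$$E(r)\leq C'\big(E(2r)-E(r)\big)+Cr^c.$$
Thus $E(r)\leq\frac{C'}{C'+1}E(2r)+Cr^c$. Iterating and using $E\leq1$, we find $\alpha\in(0,1)$ such that $E(r)\leq Cr^{n\alpha}$ for all $x$ and $r$. Morrey's Dirichlet growth theorem gives (H2).

\emph{Step 2.} We prove (H3). For a loop $\Gamma$ and $z\in\R$, Theorem A, \eqref{smooth} and \eqref{EL} give
$$\langle[\Gamma],\varphi+z\psi\rangle\leq|\Gamma|\Big(A+z\langle\mu,\psi\rangle+\frac{n-1}2Az^2\|\nabla\psi\|_n^2\Big).$$
Equivalently,
\begin{equation}\label{stab}
z\Big\langle\frac{[\Gamma]}{|\Gamma|}-\mu,\psi\Big\rangle\leq\frac{D(\Gamma)}{|\Gamma|}+\frac{n-1}2Az^2\|\nabla\psi\|_n^2.
\end{equation}
Optimizing in $z$ yields (H3).

By Lemma \ref{curve}, $\mu=[\Gamma]/|\Gamma|$ for a simple closed $C^{1,\alpha/2}$ curve, and $\int_\Gamma\varphi\cdot t=A_n^*|\Gamma|$. Approximating $\varphi$ by test fields gives $A_n\geq A_n^*$, and the reverse inequality is clear. Since $\mu$ was an arbitrary normalized extremal, (i) holds. Assertion (ii) follows from (i) and the compactness noted above. \qed

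\section{The Proof of Theorem \ref{thm2}}

In this section $n=3$. We verify (H1)--(H3) for the div-curl problem, with $A=S$.

For $\sigma\in\mathcal M_0$ let $T\sigma=\curl(-\Delta)^{-1}\sigma$ be its Biot-Savart field. By Theorem B it lies in $L^{3/2}$. It is the only divergence-free field in $L^{3/2}$ whose curl is $\sigma$, because a harmonic field in $L^{3/2}$ vanishes. Thus $S$ is the supremum of $\|T\sigma\|_{3/2}/\|\sigma\|$. Theorem \ref{thm3} with $Y=\{0\}$ shows that it is attained.

Let $B=T\mu$ be any extremal, normalized by $\|\mu\|=1$. Put $G=S^{-1/2}|B|^{-1/2}B$, with $G=0$ where $B=0$. Then
$$\|G\|_3=1,\qquad|G|G=B/S,\qquad\int B\cdot G=S.$$
Define $\varphi\in\mathcal D$ by $\nabla\varphi=\nabla\curl(-\Delta)^{-1}G$, where the right side is a Calder\'on-Zygmund operator applied to $G$. Then $\curl\varphi$ is the Leray projection of $G$.

For $\sigma\in\mathcal M_0$ we have $\langle\sigma,\psi\rangle=\int T\sigma\cdot\curl\psi$, first for test fields and then for all $\psi\in\mathcal D$. Since $T\sigma$ is divergence free, it follows that
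\begin{equation}\label{bs}
\langle\sigma,\varphi+z\psi\rangle=\int T\sigma\cdot(G+z\curl\psi)\leq S\|\sigma\|\,\|G+z\curl\psi\|_3.
\end{equation}
Taking $z=0$ gives (H1).

Next, $\int|G|G\cdot\curl\psi=\langle\mu,\psi\rangle/S$. So \eqref{bs} and \eqref{smooth} give \eqref{stab}, with $\|\curl\psi\|_3$ in place of $\|\nabla\psi\|_3$. This proves (H3).

Finally, $|B|\leq CI_1|\mu|$, so Lemma \ref{gain} gives $B\in L^q$ for some $q>3/2$. Hence $G$ and $\nabla\varphi$ belong to $L^{2q}$. Since $2q>3$, Morrey's inequality gives (H2). Lemma \ref{curve} now shows that $\curl B=[\Gamma]/|\Gamma|$ for a simple closed curve of the stated regularity. \qed

\section{The Proof of Theorem \ref{thm3}}

In this section we carry out the concentration compactness argument. As in \cite{CLT}, a normalization by dilations excludes vanishing, and the gap between the exponents, here $1<q$, excludes dichotomy. Cutting off a measure destroys the constraint $L(D)\mu=0$, but taking weak limits does not. We therefore use the profile form of the principle, due to Solimini \cite{So} and G\'erard \cite{Ge}. For gradients of $BV$ functions it was developed in \cite{AT}.

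Weak convergence of measures means convergence against $C_0(\R^n)$. The space $X$ is invariant under $\mathcal G$ and is closed under weak limits of bounded sequences. For $g(x)=a+\lambda x$ and $F\in L^q$, put $g\cdot F=\lambda^{-n/q}F\circ g^{-1}$. This is an isometry of $L^q$, and $I_s(g\mu)=g\cdot I_s\mu$. In particular $\mathcal N(g\mu)=\mathcal N(\mu)$.

We write $g_j\to\infty$ if $|a_j|+|\log\lambda_j|\to\infty$. In that case $g_j\cdot F\rightharpoonup0$ in $L^q$ for every $F$. Taking $F=I_s\mu$, which lies in $L^q$ by Theorem B, we obtain
\begin{equation}\label{weak}
g_j\mu\rightharpoonup0\qquad\text{if }\mu\in X\text{ and }g_j\to\infty.
\end{equation}
Blowing up at a point, we see from \eqref{weak} that measures in $X$ have no atoms.

Concentration will be measured by
$$\omega(\mu)=\sup_{g\in\mathcal G}\Big|\int e^{-|x|^2}d(g\mu)(x)\Big|.$$
The proof of the next lemma follows Hedberg's argument \cite{He}.

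\begin{lemma}\label{refined}
There is $\theta\in(0,1)$ such that $\|I_s\mu\|_q\leq C\|\mu\|^\theta\omega(\mu)^{1-\theta}$ for all $\mu\in X$.
\end{lemma}

\begin{proof}
Let $s_0=s/2$ and $q_0=n/(n-s_0)$. Let $M$ be the Hardy-Littlewood maximal function of $|I_{s_0}\mu|$. The kernel of $(-\Delta)^{s_0/2}e^{\Delta}$ is bounded by $C(1+|x|)^{-n-s_0}$. Together with the definition of $\omega$, this gives
$$|e^{z\Delta}\mu|\leq C\min\{z^{-s_0/2}M,\ z^{-n/2}\omega(\mu)\},\qquad z>0.$$
Insert this in $I_s\mu=c\int_0^\infty z^{s/2-1}e^{z\Delta}\mu\,dz$, and split the integral where the two bounds agree. We obtain
$$|I_s\mu|\leq CM^\theta\omega(\mu)^{1-\theta},\qquad\theta=\frac{n-s}{n-s_0}=\frac{q_0}q.$$
The maximal theorem and Theorem B, applied with $s_0$, give $\|M\|_{q_0}\leq C\|\mu\|$. The lemma follows.
\end{proof}

We call sequences $\{g_j^1\},\dots,\{g_j^K\}$ in $\mathcal G$ \emph{orthogonal} if $(g_j^i)^{-1}g_j^l\to\infty$ whenever $i\neq l$.

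\begin{lemma}\label{disjoint}
Let $\{g_j^1\},\dots,\{g_j^K\}$ be orthogonal.

(a) If $\mu_j\in X$, $\|\mu_j\|\leq1$ and $(g_j^i)^{-1}\mu_j\rightharpoonup\mu^i$ for each $i$, then $\sum_i\|\mu^i\|\leq1$.

(b) If $F^1,\dots,F^K\in L^q$, then $\|\sum_ig_j^i\cdot F^i\|_q^q\to\sum_i\|F^i\|_q^q$.
\end{lemma}

\begin{proof}
It suffices to argue along a subsequence of any given subsequence. After relabeling, we may assume that the dilation factors satisfy $\lambda_j^1\geq\dots\geq\lambda_j^K$. For $i<l$ we may then assume that the maps $(g_j^i)^{-1}g_j^l$ converge locally uniformly, either to infinity or to a constant. Let $Z$ be the finite set of these constants. If $E\subset\R^n\setminus Z$ is compact, the sets $g_j^1(E),\dots,g_j^K(E)$ are pairwise disjoint for large $j$.

For (a), recall that $\mu^i\in X$ has no atoms. So there are $\phi^i\in C_c(\R^n\setminus Z;\R^\ell)$ with $|\phi^i|\leq1$ and $\int\phi^i\cdot d\mu^i\geq\|\mu^i\|-\varepsilon$. For large $j$ the field $\sum_i\phi^i\circ(g_j^i)^{-1}$ has modulus at most one. Testing $\mu_j$ against it and letting $j\to\infty$ gives $\sum_i\|\mu^i\|\leq1+K\varepsilon$.

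For (b), approximate each $F^i$ in $L^q$ by a function with compact support in $\R^n\setminus Z$.
\end{proof}

\emph{The Proof of Theorem \ref{thm3}:} Let $\|\mu_j\|\leq1$ and $\mathcal N(\mu_j)\to C_*$. We construct orthogonal sequences $\{g_j^i\}$ and nonzero measures $\mu^i\in X$ with $(g_j^i)^{-1}\mu_j\rightharpoonup\mu^i$.

Suppose that $K\geq0$ of them have been found, and put
$$r_j^K=\mu_j-\sum_{i\leq K}g_j^i\mu^i,\qquad\omega_K=\limsup_{j\to\infty}\omega(r_j^K).$$
Then $r_j^K\in X$, and $\|r_j^K\|\leq2$ by Lemma \ref{disjoint}(a). By \eqref{weak},
\begin{equation}\label{rem}
(g_j^i)^{-1}r_j^K\rightharpoonup0\qquad\text{for }i\leq K.
\end{equation}
If $\omega_K=0$, we stop. Otherwise, by the definition of $\omega$, there are $g_j^{K+1}\in\mathcal G$ such that, along a subsequence,
$$(g_j^{K+1})^{-1}r_j^K\rightharpoonup\mu^{K+1}\in X,\qquad\|\mu^{K+1}\|\geq\omega_K/2.$$
If $(g_j^i)^{-1}g_j^{K+1}$ had a convergent subsequence for some $i\leq K$, then \eqref{rem} would give $\mu^{K+1}=0$. So the enlarged family is orthogonal. By \eqref{weak} again, $(g_j^{K+1})^{-1}\mu_j\rightharpoonup\mu^{K+1}$.

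If the construction never stops, we pass to a diagonal subsequence. In either case, Lemma \ref{disjoint}(a) gives
\begin{equation}\label{mass}
\sum_i\|\mu^i\|\leq1.
\end{equation}
In particular, $\omega_K\to0$ when there are infinitely many profiles.

Choose $F^i\in RI_s\mu^i+Y$ with $\|F^i\|_q=\mathcal N(\mu^i)\leq C_*\|\mu^i\|$. The function $\sum_{i\leq K}g_j^i\cdot F^i$ is admissible in the definition of $\mathcal N(\sum_{i\leq K}g_j^i\mu^i)$. Hence Lemmas \ref{refined} and \ref{disjoint}(b) give
$$C_*=\lim_{j\to\infty}\mathcal N(\mu_j)\leq C_*\Big(\sum_{i\leq K}\|\mu^i\|^q\Big)^{1/q}+C\omega_K^{1-\theta}.$$
Take $K$ to be the last index, or let $K\to\infty$. Since $C_*>0$, we get $\sum_i\|\mu^i\|^q\geq1$. As $q>1$, this is compatible with \eqref{mass} only if there is exactly one profile and $\|\mu^1\|=1$.

Thus $\omega_1=0$, and Lemma \ref{refined} yields
$$\|I_s((g_j^1)^{-1}\mu_j-\mu^1)\|_q=\|I_sr_j^1\|_q\to0.$$
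In particular $\mathcal N(\mu^1)=C_*$. \qed

\section{The Proof of Theorem \ref{thm4}}

In this section we reduce \eqref{canc} to problem \eqref{max} with $s=1$ and $Y=\{0\}$. Following \cite{VS2}, put
$$Q(\xi)=\big(P(\xi)^TP(\xi)\big)^{-1}P(\xi)^T,\qquad L(\xi)=\det\big(P(\xi)^TP(\xi)\big)\big(\mathrm{Id}-P(\xi)Q(\xi)\big).$$
Then $L$ is a homogeneous polynomial and $\ker L(\xi)=P(\xi)V$ for $\xi\neq0$. Hence $L(D)$ is cocanceling and $L(D)P(D)=0$. Let $R$ be the Fourier multiplier with symbol $-i|\xi|\,\xi^{\otimes(k-1)}\otimes Q(\xi)$. This symbol is smooth away from the origin and homogeneous of degree zero, so $R$ is bounded on $L^{n'}$.

For $u\in C_c^\infty$ we have $P(D)u\in X$ and $D^{k-1}u=RI_1P(D)u$. Therefore $0<C_P\leq C_*$. By Theorem \ref{thm3} there is $\mu\in X$ with $\|\mu\|=1$ such that $U=RI_1\mu$ satisfies $\|U\|_{n'}=C_*$.

A polynomial which is the sum of a finite measure and first derivatives of $L^{n'}$ functions must vanish. It is thus enough to check the next two identities on the Fourier side away from the origin, where they are immediate. First, the derivative of the symmetric tensor $U$ is symmetric, so $U=D^{k-1}u$ for some $u\in W^{k-1,n'}_{loc}$. Second, $L(\xi)\hat\mu=0$ gives $PQ\hat\mu=\hat\mu$, so $P(D)u=\mu$.

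It remains to show that $C_*\leq C_P$. Let $u_\varepsilon$ be a mollification of $u$, and let $\chi_r$ be a standard cutoff between $B(0,r)$ and $B(0,2r)$. Let $\Omega_r$ be the annulus between these balls. Choose a polynomial $p_r$ of degree at most $k-2$ so that all derivatives of $u_\varepsilon-p_r$ of order at most $k-2$ have mean zero on $\Omega_r$. For $k=1$ take $p_r=0$. Put $v_r=\chi_r(u_\varepsilon-p_r)\in C_c^\infty$. The Leibniz rule and the Poincar\'e and H\"older inequalities on $\Omega_r$ give
$$\|P(D)v_r\|_1\leq1+C\|D^{k-1}u_\varepsilon\|_{L^{n'}(\Omega_r)}.$$
The last term tends to zero as $r\to\infty$, and $D^{k-1}v_r=D^{k-1}u_\varepsilon$ on $B(0,r)$. So \eqref{canc} yields $\|D^{k-1}u_\varepsilon\|_{n'}\leq C_P$. Letting $\varepsilon\to0$ gives $C_*\leq C_P$, and $u$ is the required extremal. \qed

\end{document}
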